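\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Crit}{Crit}
\newcommand{\fine}{\mathcal{C}^\dagger}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\p}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\pit}[1]{\medskip\noindent\textit{#1.}}

\title{Ivanov's metaconjecture for bounded fine graphs of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A fine graph of a surface is any homeomorphism-invariant graph whose vertices are essential simple closed curves, including all the nonseparating ones. It is bounded if its edges join curves at uniformly bounded distance in the fine curve graph. For a closed, orientable surface of positive genus, we prove that a bounded fine graph has the homeomorphism group as its automorphism group exactly when it is connected. The rule that defines the edges is otherwise arbitrary. More generally, the homeomorphism group is maximal among groups that permute the curves by uniform quasi-isometries of the fine curve graph.
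\end{abstract}

\section{Introduction}

Throughout, $S$ is a closed, connected, orientable surface of genus at least one, and a \textit{curve} is an essential, topologically embedded circle in $S$. The \textit{fine curve graph} $\fine(S)$ has one vertex for each curve. Two curves are adjacent if they are disjoint or, when $S$ is the torus, if they meet at most once. We write $d$ for the path metric of $\fine(S)$.

A \textit{fine graph} of $S$ is a graph $\Gamma$ whose vertices are curves, whose vertex set contains every nonseparating curve, and whose vertex and edge sets are invariant under $\Homeo(S)$. We call $\Gamma$ \textit{bounded} if $d(a,b)$ is bounded as $\{a,b\}$ ranges over the edges of $\Gamma$. We prove the following.

\begin{theorem}\label{maintheorem}
Let $\Gamma$ be a bounded fine graph of $S$. The natural map
\[
\Homeo(S)\to\Aut\Gamma
\]
is an isomorphism if and only if $\Gamma$ is connected.
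\end{theorem}

Nothing else is assumed about the edges. They may join curves that meet in Cantor sets, they may fall into uncountably many orbits, and they need not form a Borel set. The connected bounded fine graphs are precisely those whose vertex set includes into $\fine(S)$ as a quasi-isometry.

The hypotheses are easy to check. A fine graph with finitely many orbits of edges is bounded. A fine graph with at least one edge is connected as soon as the graph it induces on isotopy classes is connected (see Section~\ref{sec:main}). For instance, Theorem~\ref{maintheorem} applies for every $k\geq1$ if adjacency means $|a\cap b|\leq k$, or $|a\cap b|=k$, or $d(a,b)\leq k$. The complete graph shows that boundedness cannot simply be omitted.

\p{The fine curve graph and its variants} Bowden--Hensel--Webb \cite{BHW} introduced $\fine(S)$ and proved that it is hyperbolic. Building on work of Farb--Margalit, Long--Margalit--Pham--Verberne--Yao \cite{LMPVY} identified $\Aut\fine(S)$ with $\Homeo(S)$ in genus at least two. Le~Roux--Wolff \cite{LRW} did the same for the graph of nonseparating curves that are disjoint or cross once, and Booth--Minahan--Shapiro \cite{BMS} did so for the graph of curves that meet at most once. There are versions for nonorientable and planar surfaces \cite{KK,LRW,SWWZ} and for curves of restricted regularity \cite{Booth,BNV,LRW}. These proofs recognize particular configurations of curves in a particular graph. For closed orientable surfaces, Theorem~\ref{maintheorem} gives a single new proof of the three theorems on topological curves in \cite{LMPVY,LRW,BMS}.

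\p{Ivanov's metaconjecture and quasi-isometries} Ivanov computed the automorphism group of the classical curve graph \cite{Ivanov} and proposed that every sufficiently rich object naturally associated to a surface has the extended mapping class group as its automorphism group \cite{Ivanov15}. Brendle--Margalit \cite{BM} confirmed this for a wide class of complexes defined by disjointness.

Le~Roux--Wolff \cite[Section 1.4]{LRW} formulated the fine counterpart: all reasonable variants of $\fine(S)$ should be quasi-isometric and should have the same automorphism group. Theorem~\ref{maintheorem} confirms their expectation about automorphisms for all fine graphs that are naturally quasi-isometric to $\fine(S)$. As a unifying statement they suggested an analogue, which they considered out of reach, of the theorem of Rafi--Schleimer \cite{RS} that quasi-isometries of the curve graph are close to automorphisms. We prove a rigidity theorem of this kind for uniform groups of permutations.

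A \textit{family} on $S$ is a nonempty union $X$ of isotopy classes of curves. A \textit{fine metric} on $X$ is a $\Homeo_0(S)$-invariant metric $\rho$ such that, for some $K\geq1$,
\begin{equation}\label{eq:qi}
K^{-1}d-K\leq\rho\leq Kd+K.
\end{equation}

\begin{theorem}\label{metrictheorem}
Let $(X,\rho)$ and $(X',\rho')$ be families with fine metrics on closed, connected, orientable surfaces $S$ and $S'$ of positive genus. Every bijective isometry $X\to X'$ is induced by a unique homeomorphism $S\to S'$.
\end{theorem}

\begin{corollary}\label{uniform}
Let $H$ be a group of permutations of a family $X$ that contains $\Homeo_0(S)$. If the elements of $H$ are quasi-isometries of $(X,d)$ with common constants, then each of them is induced by a homeomorphism of $S$.
\end{corollary}

We do not prove that an individual quasi-isometry of $\fine(S)$ is close to a homeomorphism. Nor do we treat graphs whose vertices are multicurves or subsurfaces.

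\p{Subgraphs of the fine curve graph} The method also applies to subgraphs of $\fine(S)$, however distorted, such as the one spanned by a single isotopy class or, in genus at least three, by the separating curves.

\begin{theorem}\label{subgraphs}
Let $S$ have genus at least two, and let $X$ be a family that spans a connected subgraph of $\fine(S)$. Every automorphism of this subgraph is induced by a unique homeomorphism of $S$.
\end{theorem}

\p{Sketch of the proof of Theorem~\ref{maintheorem}} We apply Theorem~\ref{metrictheorem} to the path metric of $\Gamma$. Since the edges are unknown, we cannot begin by recognizing configurations. We show instead that isometries are automatically continuous. Hyperbolicity lets us topologize the set of curves using only the metric $\rho$. We then prove that curves close to $a$ in this topology lie in a thin annulus about $a$. A subsurface projection argument gives a first instance of such control, and critical points spread it to all curves.

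\pit{Critical points versus pencils} Fix a large $r$. A point $p\in S$ is \textit{critical} for a pair of curves if, arbitrarily close to that pair, a small perturbation near $p$ can change whether $\rho\leq r$. The model is the touching point of a pants pair of \cite{BMS}, which is critical for the relation of disjointness. Critical points lie on both curves, and they are unchanged by any isometry that fixes a neighborhood of one of the two curves. This forces isometries to preserve \textit{pencils}, the connected components of the set of curves through a point. Pencils recover the surface.

\p{Paper outline} Section~\ref{sec:critical} collects preliminaries and introduces critical points. Section~\ref{sec:topology} constructs the topology, and Section~\ref{sec:protected} compares it with the topology of the surface. Section~\ref{sec:pencils} treats pencils. The results stated above are proved in Section~\ref{sec:main}.

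\section{Curves and their critical points}\label{sec:critical}

Here we fix notation, list the results that we import, and establish the basic properties of critical points in Lemma~\ref{crit}.

\p{Notation} Let $G=\Homeo_0(S)$, with the topology of uniform convergence. All isotopies start at the identity. For an open set $U\subset S$, let $G_U$ be the group of time-one maps of isotopies supported in a compact subset of $U$. A \textit{class} is a $G$-orbit of curves. If $X$ is a family, then $X(U)$ is the set of its curves that are contained in $U$, and $X_U$ is the set of its curves that meet $U$. The curves that miss $U$ are exactly those fixed by $G_U$.

We use freely that curves, arcs and finite graphs in $S$ are tame, and that two curves in an open annulus $W\subset S$ differ by an element of $G_W$; see \cite{Epstein}. In particular, any isotopy of a curve within itself extends to an isotopy of $S$ supported in a given neighborhood of the curve. We call this \textit{sliding} along the curve. If $a$ is a curve and $u\in G$ is close enough to the identity, then $a$ and $ua$ miss a common parallel copy of $a$, so
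\begin{equation}\label{eq:small}
d(a,ua)\leq2.
\end{equation}

\p{Imported results} The first two facts below are due to Edwards--Kirby \cite[Corollaries 1.1--1.3 and their proofs]{EK}. The third is due to Bowden--Hensel--Webb \cite[Theorem 3.8 and Section 5]{BHW}; see \cite[Remark 3.2]{BHW} for the passage from smooth to topological curves.
\begin{enumerate}[label=(F\arabic*)]
\item\label{frag} \textit{Fragmentation.} The group $G$ is locally connected. If $U$ is a union of open sets $U_i$, then the groups $G_{U_i}$ generate $G_U$. If $U_1,\dots,U_m$ is an open cover of $S$ and $V\subset G$ is an identity neighborhood, then every element close enough to the identity is a product $g_1\cdots g_m$ with $g_i\in V\cap G_{U_i}$.
\item\label{ext} \textit{Isotopy extension.} An isotopy of an open set $U\subset S$ agrees, on any given compact subset, with a compactly supported isotopy of $U$.
\item\label{hyp} \textit{Hyperbolicity.} The graph $\fine(S)$ is connected and Gromov hyperbolic, and $G$ contains two loxodromic elements with no common fixed point at infinity. In particular, every class is unbounded.
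\end{enumerate}

\begin{lemma}\label{generate}
The stabilizers in $G$ of two distinct curves generate $G$. A homeomorphism of $S$ that preserves every curve in some class is the identity.
\end{lemma}

\begin{proof}
Let $a\neq b$ be curves, and let $L$ be the group generated by their stabilizers. Then $L$ contains $G_{S\setminus a}$ and $G_{S\setminus b}$. Sliding along $a$ carries any point of $a$ into the nonempty set $a\setminus b$. After conjugating, we see that every point of $S$ has a neighborhood $U$ with $G_U\subset L$. So $L=G$ by \ref{frag}. The second statement holds because each point is the intersection of the curves of the class that contain it.
\end{proof}

\p{Critical points} An \textit{invariant relation} on a family $X$ is a symmetric function $E\colon X\times X\to\{0,1\}$ with $E(gx,gy)=E(x,y)$ for all $g\in G$. A point $p\in S$ is \textit{critical} for $(x,b)\in X\times X$ if, for every open $U\ni p$ and every identity neighborhood $V\subset G$, there are $u\in V$ and $g\in V\cap G_U$ with
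\[
E(x,ub)\neq E(x,gub).
\]
We denote the set of critical points by $\Crit(x,b)$. By definition, $\Crit(gx,gb)=g\Crit(x,b)$ for $g\in G$.

\begin{lemma}\label{crit}
Let $E$ be an invariant relation on $X$, and let $x,b\in X$.
\begin{enumerate}[label=(\arabic*)]
\item We have $\Crit(x,b)=\Crit(b,x)\subset x\cap b$.
\item If $u\mapsto E(x,ub)$ is not constant on any identity neighborhood in $G$, then $\Crit(x,b)\neq\emptyset$.
\item Let $h$ be a permutation of $X$ that preserves $E$ and fixes $ub$ for all $u\in G$ near the identity. Then $\Crit(hx,b)=\Crit(x,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Invariance and symmetry give
\[
E(x,ub)=E(b,u^{-1}x),\qquad E(x,gub)=E\bigl(b,(u^{-1}g^{-1}u)u^{-1}x\bigr).
\]
If $u$ and $g$ are close to the identity and $g$ is supported near $p$, then the same is true of $u^{-1}$ and $u^{-1}g^{-1}u$. Hence $\Crit(x,b)=\Crit(b,x)$. If $g\in G_{S\setminus x}$, then $E(x,gub)=E(x,ub)$. So critical points lie on $x$, and by symmetry on $b$.

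(2) Suppose that no point is critical. By compactness there are an open cover $U_1,\dots,U_m$ of $S$ and an identity neighborhood $V_0$ such that $E(x,ub)=E(x,gub)$ whenever $u\in V_0$ and $g\in V_0\cap G_{U_i}$. Choose an identity neighborhood $V$ with $V^m\subset V_0$. By \ref{frag}, every $w$ near the identity is a product $g_1\cdots g_m$ with $g_i\in V\cap G_{U_i}$. Removing the factors one at a time from the left gives $E(x,wb)=E(x,b)$.

(3) For $u$ near the identity, $E(hx,ub)=E(hx,h(ub))=E(x,ub)$. Critical points depend only on these values.
\end{proof}

If $\rho$ is a fine metric on $X$, let $E_r$ be the invariant relation that equals $1$ exactly when $\rho\leq r$.

\begin{lemma}\label{wall}
Let $\rho$ be a fine metric on $X$, let $a\in X$, and let $C\subset X$ be a class. For all sufficiently large $r$, there is $b\in C$ such that $d(a,b)\geq3$ and $(a,b)$ has a critical point for $E_r$.
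\end{lemma}

\begin{proof}
Fix $c\in C$ and let $r\geq\max\{\rho(a,c),5K\}$. The function $g\mapsto E_r(a,gc)$ is nonconstant, because $C$ is unbounded. Since $G$ is connected, it fails to be locally constant at some $g_0$. Put $b=g_0c$. Then $\Crit(a,b)\neq\emptyset$ by Lemma~\ref{crit}(2). There are elements $u$ arbitrarily near the identity with $\rho(a,ub)>r$, and hence with $d(a,ub)\geq5$. So $d(a,b)\geq3$ by \eqref{eq:small}.
\end{proof}

\section{The coarse topology}\label{sec:topology}

In this section and the next, $X$ is a family with a fine metric $\rho$, and $H$ is the group of all bijective isometries of $(X,\rho)$. Our aim here is the following proposition.

\begin{proposition}\label{topology}
There are topologies on $H$ and $X$, determined by the metric space $(X,\rho)$ alone, with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item The group $H$ is a topological group, and the maps $G\to H$ and $H\times X\to X$ are continuous.
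\item The sets $Vx$, for $V$ an identity neighborhood in $H$, form a neighborhood basis at $x\in X$. Some of them are bounded.
\item For every open $U\subset S$, the set $X_U$ is open.
\end{enumerate}
\end{proposition}

We call these the \textit{coarse topologies}. They are modeled on pointwise convergence at infinity. The use of \eqref{eq:small} together with hyperbolicity to obtain continuity goes back to Bowden--Hensel--Mann--Militon--Webb \cite{BHMMW}; see also Long--Tan \cite{LT} for the action on the boundary. The point of the next lemma is that $R_0$ does not depend on $R$.

\begin{lemma}\label{center}
There is $R_0$ with the following property. For every $x\in X$ and $R\geq0$ there is a finite set $F\subset X$ such that any $h\in H$ with $\rho(hy,y)\leq R$ for all $y\in F$ satisfies $\rho(hx,x)\leq R_0$.
\end{lemma}

\begin{proof}
Let $f_1,f_2\in G$ be the loxodromic elements of \ref{hyp}. For any curve $x$, the rays $f_1^nx$, $f_1^{-n}x$ and $f_2^nx$, $n\geq0$, lie in the class of $x$, and any two of them concatenate to a quasi-geodesic. The group $\Homeo(S)$ acts isometrically on $\fine(S)$, permutes the classes, and has finitely many orbits of curves. So every curve $x$ is the origin of three rays $x_1(n),x_2(n),x_3(n)$ in its own class, any two of which concatenate to a quasi-geodesic with constants independent of $x$.

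Let $x\in X$. By \eqref{eq:qi}, the images of these quasi-geodesics under elements of $H$ are again uniform quasi-geodesics in $\fine(S)$. Write $(y\cdot z)_w$ for the Gromov product with respect to $d$. By the Morse lemma there is $M$, independent of $x$, such that
\begin{equation}\label{eq:morse}
\bigl(hx_i(n)\cdot hx_j(n)\bigr)_{hx}\leq M\qquad(h\in H,\ n\geq0,\ i\neq j).
\end{equation}
Let $\delta$ be a constant for the four-point condition $(y\cdot z)_w\geq\min\{(y\cdot t)_w,(t\cdot z)_w\}-\delta$. Put $y_i=x_i(n)$, with $n$ so large that $d(x,y_i)>K(R+K)+M+2\delta$ for all $i$, and let $F=\{y_1,y_2,y_3\}$.

Suppose that $h$ moves each $y_i$ by at most $R$, and put $z_i=hy_i$. Then
\[
(y_i\cdot z_i)_x\geq d(x,y_i)-d(y_i,z_i)>M+2\delta.
\]
Since $(y_i\cdot y_j)_x\leq M$, two applications of the four-point condition give $(z_i\cdot z_j)_x\leq M+2\delta$ for $i\neq j$. Also $(z_i\cdot z_j)_{hx}\leq M$ by \eqref{eq:morse}. On the other hand,
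\[
(z_i\cdot hx)_x+(z_i\cdot x)_{hx}=d(x,hx)
\]
for each $i$. For two indices $i\neq j$, the same one of the two summands is at least $d(x,hx)/2$. Hence $(z_i\cdot z_j)_w\geq d(x,hx)/2-\delta$ for some $w\in\{x,hx\}$. It follows that $d(x,hx)\leq2M+6\delta$, and we take $R_0=K(2M+6\delta)+K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{topology}]
For finite $F\subset X$, let
\[
V_R(F)=\{h\in H:\rho(hy,y)\leq R\text{ for all }y\in F\}.
\]
By Lemma~\ref{center}, the filter generated by these sets as $F$ varies is the same for all $R\geq R_0$. It therefore depends only on $(X,\rho)$. We have
\[
V_R(F)^{-1}=V_R(F),\qquad hV_R(F)h^{-1}=V_R(hF),\qquad V_R(F)^2\subset V_{2R}(F).
\]
So this filter is the filter of identity neighborhoods of a group topology on $H$. Taking $R\geq3K$ and using \eqref{eq:small}, we see that $G\to H$ is continuous. Give each $H$-orbit in $X$ its topology as a coset space of $H$, and give $X$ the disjoint union topology. Statements (1) and (2) follow, the set $V_R(\{x\})x$ being bounded.

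We claim that $X$ is Hausdorff. Write $x\sim y$ if $y\in Vx$ for every identity neighborhood $V\subset H$. This is an $H$-invariant equivalence relation whose equivalence classes are bounded. If $x\sim y$ and $x\neq y$, then the equivalence class of $x$ is preserved by the stabilizers of $x$ and $y$, and hence by $G$ (Lemma~\ref{generate}). This contradicts \ref{hyp}. So for $x\neq y$ there is $V$ with $y\notin V^{-1}Vx$, and then $Vx$ and $Vy$ are disjoint. This proves the claim.

The complement of $X_U$ is the fixed set of $G_U$, which is closed because $X$ is Hausdorff. This proves (3).
\end{proof}

\section{Protected points}\label{sec:protected}

Proposition~\ref{topology}(3) says that a curve close to $a$ passes near every point of $a$. Such a curve could still have long fingers reaching into the rest of the surface. This section rules that out.

\begin{proposition}\label{upper}
For every open $W\subset S$, the set $X(W)$ is open in the coarse topology.
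\end{proposition}

Call a point $q\in S$ \textit{protected} for $x\in X$ if there are neighborhoods $\cN\subset X$ of $x$ and $U\subset S$ of $q$ such that every curve in $\cN$ misses $U$. This condition on $(x,q)$ is $G$-invariant. Since $S\setminus W$ is compact, it suffices to show that every point off $x$ is protected for $x$. We do so in two steps.
\begin{enumerate}[leftmargin=4\parindent]
\item[Step 1.] Some curve has a protected point (Lemma~\ref{someprotected}).
\item[Step 2.] Every point off a curve is protected for that curve (Lemma~\ref{allprotected}).
\end{enumerate}

\subsection{Step 1: Existence of a protected point}

We use marked points, following \cite{BHW}. For a finite set $P\subset S$, the \textit{surviving curve graph} has as vertices the isotopy classes in $S\setminus P$ of curves that miss $P$. (Curves are still required to be essential in $S$.) Two vertices are adjacent if they have representatives that are adjacent in $\fine(S)$. Let $d_P$ be the path metric. If $P\subset Q$ are finite sets disjoint from $a\cup b$, then
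\begin{equation}\label{eq:marked}
d_P(a,b)\leq d_Q(a,b)\leq d(a,b).
\end{equation}
The first inequality comes from forgetting points. For the second, move a geodesic of $\fine(S)$ off $Q$ by a homeomorphism supported near $Q$.

Let $x$ be a curve that misses $P$. Remove from $S$ a thin open annulus about $x$, and let $Y$ be a component of what remains. Assume that $Y$ contains at least three points of $P$. A curve in $S\setminus P$ \textit{cuts} $Y$ if it cannot be isotoped off $Y$ in $S\setminus P$. We need the following standard facts.
\begin{enumerate}[label=(S\arabic*)]
\item\label{nocut} If $v$ does not cut $Y$, then $d_P(v,x)\leq1$. If $v$ cuts no such component, then $d_P(v,x)=0$.
\item\label{lip} A curve that cuts $Y$ has a nonempty, bounded subsurface projection to the curve graph of $Y\setminus P$. Let $d_Y(v,w)$ be the diameter of the union of the projections of $v$ and $w$. It satisfies the triangle inequality, and there is $B$ such that $d_Y(v,w)\leq B$ whenever $v$ and $w$ cut $Y$ and $d_P(v,w)\leq1$ \cite[Section 2]{MM2}. (On the torus, the arcs of such $v$ and $w$ in $Y$ meet at most once, which also gives a bound.)
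\item\label{push} Some element of $G_{\operatorname{int}Y}$ fixes $P$ pointwise and has unbounded orbits in the curve graph of $Y\setminus P$. Indeed, pushing one marked point along a filling loop gives a pseudo-Anosov map \cite{Kra}, and such maps have unbounded orbits \cite{MM1}.
\end{enumerate}

\begin{lemma}\label{someprotected}
Some curve of $X$ has a protected point.
\end{lemma}

\begin{proof}
Suppose not. Then $X_U$ is dense for every nonempty open $U\subset S$, and it is open by Proposition~\ref{topology}(3). Let $\cU\subset X$ be a nonempty bounded open set. We will take a curve of $\cU$ that is farthest from a base curve and produce one that is farther.

\pit{A farthest curve} Fix a curve $o$ whose geometric intersection number with some curve of $\cU$ is at least two. Let $m$ be the maximum of $d_P(o,x)$ over all $x\in\cU$ and all finite sets $P$ disjoint from $o\cup x$. By \eqref{eq:marked} this maximum exists, and $m\geq2$. Choose $x$ and $P$ that realize it. By \eqref{eq:marked} we may enlarge $P$ so that it has at least three points in each component of $S\setminus x$.

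Let $Y_1$ and $Y_2$ be the components of the complement of a thin annulus about $x$. If $x$ is nonseparating there is only $Y_1$, and everything with index $2$ should be omitted below. By \ref{nocut}, the curve $o$ cuts each $Y_i$. Take $B$ as in \ref{lip}, valid for each $Y_i$. By \ref{push}, there are $f_i\in G_{\operatorname{int}Y_i}$ that fix $P$ pointwise and satisfy
\begin{equation}\label{eq:twist}
d_{Y_i}(o,f_i^{-1}o)>2Bm.
\end{equation}
Let $T=\{f_1^{e_1}f_2^{e_2}:e_i\in\{0,1\}\}$. Every element of $T$ fixes $x$, so $\cU_0=\bigcap_{f\in T}f^{-1}\cU$ is an open neighborhood of $x$.

\pit{A curve of $\cU_0$ that cuts each $Y_i$} Choose an arc $\alpha_i\subset\operatorname{int}Y_i$ from a point $q_i\in P$ to another point of $P$. By continuity of the action, there are an open neighborhood $\cU_1$ of $x$ and small open disks $D_i\subset Y_i$, with $D_i\cap P=\{q_i\}$, such that $G_{D_1}G_{D_2}\,\cU_1\subset\cU_0$. The open set $\cU_1\cap X_{D_1}\cap X_{D_2}$ is nonempty. Choose a curve $y$ in it. After a small perturbation, $y$ misses $P$.

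As $y$ meets $D_i$, there are points $z,z'\in D_i\setminus y$ joined by an arc in $D_i$ that crosses $y$ once. Choose $g,g'\in G_{D_i}$ with $g(z)=g'(z')=q_i$. The paths $g^{-1}\alpha_i$ and $g'^{-1}\alpha_i$ differ, up to homotopy, by that arc. So $gy$ and $g'y$ have different mod $2$ intersection numbers with $\alpha_i$. Let $g_i\in\{g,g'\}$ be the choice that gives an odd number. Then $y'=g_1g_2y$ lies in $\cU_0$, misses $P$, and has odd intersection number with each $\alpha_i$. These parities are invariant under isotopy in $S\setminus P$, so $y'$ cuts each $Y_i$.

\pit{A farther curve} By \eqref{eq:twist}, there are $e_i\in\{0,1\}$ with $d_{Y_i}(f_i^{-e_i}o,y')>Bm$. Put $x'=f_1^{e_1}f_2^{e_2}y'$. This curve lies in $\cU$, misses $P$, and cuts each $Y_i$. Since $f_j$ does not affect projections to $Y_i$ for $j\neq i$, we have $d_{Y_i}(o,x')>Bm$ for each $i$.

A $d_P$-geodesic from $o$ to $x'$ has length at most $m$, by maximality. By \ref{lip}, for each $i$ it has a vertex $w_i$ that does not cut $Y_i$. If $x$ is nonseparating, or if $w_1=w_2$, then \ref{nocut} shows that $w_1$ is the vertex of $x$, which is at distance $m$ from $o$. Otherwise $w_1$ and $w_2$ are distinct vertices of the geodesic, each at distance at least $m-1$ from $o$, so one of them is at distance at least $m$. In every case some $w_i$ is at distance at least $m$ from $o$. This vertex is not the endpoint $x'$, because $x'$ cuts $Y_i$. Hence $d_P(o,x')\geq m+1$, a contradiction.
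\end{proof}

\subsection{Step 2: Every point off a curve is protected}

The idea is to pin a curve $a$ at each of its points by a critical point, using only curves for which $q$ is already protected.

\begin{lemma}\label{allprotected}
If $a\in X$ and $q\in S\setminus a$, then $q$ is protected for $a$.
\end{lemma}

\begin{proof}
By Lemma~\ref{someprotected} and $G$-invariance, there is a class $C\subset X$ all of whose curves have protected points. Take $r$ and $b\in C$ as in Lemma~\ref{wall}. Critical points will refer to $E_r$, which is preserved by $H$.

The group $G_{S\setminus b}$ is transitive on each component of $S\setminus b$. So some component $\Omega$ consists of points protected for $b$. Let $Y$ be the component of $S\setminus a$ that contains $q$. The curve $b$ meets $Y$, since otherwise a parallel copy of $a$ in $Y$ would give $d(a,b)\leq2$. As $b\subset\overline{\Omega}$, the set $\Omega$ meets $Y$ too. After moving $b$ by an element of $G_Y$, we may therefore assume that $q$ is protected for $b$. We still have a point $p\in\Crit(a,b)$.

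Let $s_t$, $t\in[0,1]$, be an isotopy that slides along $a$, fixes $q$, and carries $p$ once around $a$. Put $b_t=s_tb$. Then $q$ is protected for every $b_t$, and
\begin{equation}\label{eq:pinned}
a=\bigcup_t\Crit(a,b_t).
\end{equation}
The curves $b_t$ form a compact subset of $X$. So they lie in an open set $\cN_1$ whose curves all miss one open neighborhood $U$ of $q$. By compactness and continuity of the action, there are an identity neighborhood $V\subset H$ and an open set $\cN_2$ containing every $b_t$ such that $V\cN_2\subset\cN_1$.

Let $h\in V$ and $g\in G_U$. The isometry $\ell=h^{-1}gh$ fixes every curve of $\cN_2$. By Lemma~\ref{crit},
\[
\Crit(a,b_t)=\Crit(\ell a,b_t)\subset\ell a
\]
for all $t$. So $a\subset\ell a$ by \eqref{eq:pinned}. Both are circles, so $\ell a=a$. Thus $ha$ is fixed by every $g\in G_U$, which means that $ha$ misses $U$. We have shown that every curve in the neighborhood $Va$ of $a$ misses $U$.
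\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
Let $a\in X(W)$. By Lemma~\ref{allprotected}, the compact set $S\setminus W$ is covered by finitely many open sets, each of which is missed by all curves in some neighborhood of $a$. The intersection of these neighborhoods lies in $X(W)$.
\end{proof}

\section{Pencils}\label{sec:pencils}

We now recover the surface from a single class of curves. No coarse geometry is used in this section.

Call a topology on a family $X$ \textit{admissible} if $G$ acts by homeomorphisms, the orbit maps $G\to X$ are continuous, and $X(W)$ is open for every open $W\subset S$. The last condition implies:
\begin{equation}\label{eq:limit}
\text{if }a_n\to a,\ p_n\in a_n\text{ and }p_n\to p,\text{ then }p\in a.
\end{equation}
Call an invariant relation on a class \textit{sharp} if some pair of distinct curves has a critical point.

\begin{proposition}\label{reconstruct}
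Let $C$ and $C'$ be classes on surfaces $S$ and $S'$, with admissible topologies and sharp invariant relations $E$ and $E'$. Let $\varphi\colon C\to C'$ be a homeomorphism with $E'(\varphi(x),\varphi(y))=E(x,y)$ for all $x,y\in C$. Then $\varphi$ is induced by a homeomorphism $S\to S'$.
\end{proposition}

We keep these hypotheses for the rest of the section and write $G'=\Homeo_0(S')$.

\subsection{Pencils and their base points}

For $p\in S$, let $G(p)$ be the group of time-one maps of isotopies that fix $p$ at all times. A \textit{pencil at $p$} is the $G(p)$-orbit of a curve of $C$ through $p$.

The \textit{track} of $p$ under an isotopy $g_t$ is the path $t\mapsto g_t(p)$. Evaluation at $p$ is a fiber bundle $G\to S$. So if the track of $p$ is a null-homotopic loop, then $g_1\in G(p)$.

\begin{lemma}\label{pencils}
Let $p\in S$.
\begin{enumerate}[label=(\arabic*)]
\item Two curves of $C$ through $p$ that lie in a common open annulus belong to the same pencil at $p$.
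\item The pencils at $p$ are closed, and they are the connected components of $\{a\in C:p\in a\}$.
\item If $\cP$ is a pencil at $p$ and $a\in\cP$, then $G_{S\setminus\{p\}}a$ is dense in $\cP$.
\item The only point that lies on every curve of a pencil at $p$ is $p$.
\item Any two pencils at distinct points have a curve in common.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take an isotopy supported in the annulus that carries the first curve to the second. Then slide along the second curve until the track of $p$ closes up with winding number zero in the annulus.

(2) The set $\{a\in C:p\in a\}$ is closed by admissibility. The pencils at $p$ partition it, and they are relatively open by (1) and admissibility. Each is connected, being a continuous image of $G(p)$.

(3) Let $g\in G(p)$ and let $D$ be a small open disk about $p$. By \ref{ext}, some $k\in G_{S\setminus\{p\}}$ agrees with $g$ outside $D$. Then $g^{-1}k$ is close to the identity. So $G_{S\setminus\{p\}}$ is dense in $G(p)$.

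(4) A curve can be moved off any point other than $p$ by an element of $G_{S\setminus\{p\}}$.

(5) Let $\cP$ and $\cQ$ be pencils at $p\neq q$. Choose $a\in\cP$, $b\in\cQ$ and a point $z\in a\setminus\{p\}$. There is an isotopy $g_t$ with $g_1a=b$, and after sliding along $b$ we may assume $g_1(z)=q$. The track of $z$ is homotopic rel endpoints to a path that avoids $p$. Let $k_t$ be an isotopy that fixes $p$ and drags $z$ along this path. Then $k_1a\in\cP$. The map $g_1k_1^{-1}$ is the endpoint of an isotopy under which the track of $q$ is a null-homotopic loop. So it lies in $G(q)$. It takes $k_1a$ to $b$, and hence $k_1a\in\cQ$.
\end{proof}

\subsection{Pencils are preserved}

The next lemma is the link between the two surfaces. Moving a pair of curves in $S$ away from their intersection does not move the critical points of the image pair in $S'$.

\begin{lemma}\label{frozen}
Let $x,b\in C$ and $g\in G_{S\setminus(x\cap b)}$. Then
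\[
\Crit(\varphi(gx),\varphi(gb))=\Crit(\varphi(x),\varphi(b)).
\]
\end{lemma}

\begin{proof}
Suppose first that $g\in G_{S\setminus b}$. Then $g$ is the identity on an open set $W\supset b$, so it fixes every curve of $C(W)$. The permutation $\varphi g\varphi^{-1}$ of $C'$ preserves $E'$ and fixes a neighborhood of $\varphi(b)$ pointwise. The conclusion follows from Lemma~\ref{crit}(3). By Lemma~\ref{crit}(1), it also holds if $g\in G_{S\setminus x}$.

In general, \ref{frag} gives $g=g_1\cdots g_n$ with each $g_i$ in $G_{S\setminus x}$ or $G_{S\setminus b}$. Put $k_i=g_1\cdots g_i$ and $k_0=1$. The pair $(k_ix,k_ib)$ is obtained from $(k_{i-1}x,k_{i-1}b)$ by applying $k_{i-1}g_ik_{i-1}^{-1}$, which lies in $G_{S\setminus k_{i-1}x}$ or $G_{S\setminus k_{i-1}b}$. So the first paragraph applies at each stage.
\end{proof}

\begin{lemma}\label{commonpoint}
For every pencil $\cP\subset C$, some point of $S'$ lies on all curves of $\varphi(\cP)$.
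\end{lemma}

\begin{proof}
Let $\cP$ be a pencil at $p$ and fix $a\in\cP$. The set $\{g'\in G':g'\varphi(a)\in\varphi(\cP)\}$ is closed, nonempty and proper. As $G'$ is connected, this set is not open. Hence there is $b\in\cP$ such that the continuous map
\[
G'\to C,\qquad u\mapsto b^u:=\varphi^{-1}(u\varphi(b))
\]
takes values outside $\cP$ on every identity neighborhood.

Let $D_n\subset S$ be closed disks that contain $p$ in their interiors and shrink to $p$. We claim that for each $n$ there are $x_n\in C$, and $u_n\in G'$ within $1/n$ of the identity, such that the curve $b_n=b^{u_n}$ satisfies
\begin{equation}\label{eq:claim}
x_n\cap b_n\subset D_n\qquad\text{and}\qquad\Crit(\varphi(x_n),\varphi(b_n))\neq\emptyset.
\end{equation}

\pit{Proof of the claim} Since $E$ is sharp and $G$ is transitive on $C$, there is $y\neq b$ in $C$ with $\Crit(b,y)\neq\emptyset$. The set $b\cap y$ lies in a closed arc of $b$. After moving $y$ by a slide along $b$, we may assume that $b\cap y\subset\operatorname{int}D_n$ and $p\in\Crit(b,y)$. Choose an open annulus $W\supset b$ and an open set $W_0\supset y$ with $W\cap W_0\subset D_n$.

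Choose a connected open identity neighborhood $V\subset G'$, lying within $1/n$ of the identity, such that $b^u\subset W$ for all $u\in V$. Take $v\in V$ with $b^v\notin\cP$. By Lemma~\ref{pencils}(1), the point $p$ lies in the open set $U=S\setminus b^v$. Because $p\in\Crit(b,y)$, there are curves $y_1,y_2\in C(W_0)$ that differ by an element of $G_U$ and satisfy $E(b,y_1)\neq E(b,y_2)$. On the other hand, $G_U$ fixes $b^v$, so $E(b^v,y_1)=E(b^v,y_2)$. Hence one of $y_1$ and $y_2$, which we call $x_n$, satisfies $E(x_n,b)\neq E(x_n,b^v)$.

The function $u\mapsto E(x_n,b^u)=E'(\varphi(x_n),u\varphi(b))$ is thus nonconstant on the connected set $V$. It fails to be locally constant at some $u_n\in V$. Lemma~\ref{crit}(2), applied on $S'$, gives the second part of \eqref{eq:claim}. The first part holds because $x_n\subset W_0$ and $b_n\subset W$.

\pit{Passing to the limit} Choose $p_n'\in\Crit(\varphi(x_n),\varphi(b_n))$. After passing to a subsequence, $p_n'\to p'\in S'$. Let $g\in G_{S\setminus\{p\}}$. For large $n$ we have $g\in G_{S\setminus D_n}$. So Lemmas~\ref{frozen} and~\ref{crit}(1) give
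\[
p_n'\in\Crit(\varphi(gx_n),\varphi(gb_n))\subset\varphi(gb_n).
\]
Since $b_n\to b$, we have $\varphi(gb_n)\to\varphi(gb)$, and hence $p'\in\varphi(gb)$ by \eqref{eq:limit}. The set of $c\in C$ with $p'\in\varphi(c)$ is closed, and it contains $G_{S\setminus\{p\}}b$. By Lemma~\ref{pencils}(3), it contains $\cP$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{reconstruct}]
Let $\cP$ be a pencil at $p$. By Lemmas~\ref{commonpoint} and~\ref{pencils}(2), the connected set $\varphi(\cP)$ lies in a pencil $\cP'$. The hypotheses are symmetric, so $\varphi^{-1}(\cP')$ lies in a pencil $\cQ\supset\cP$. By Lemma~\ref{pencils}(4), $\cQ$ is a pencil at $p$. So $\cQ=\cP$ and $\varphi(\cP)=\cP'$. By symmetry, $\varphi$ induces a bijection between the pencils of $C$ and those of $C'$.

Every pencil has a unique base point, and every point is the base point of a pencil. By Lemma~\ref{pencils}(5), two distinct pencils have the same base point if and only if they are disjoint. So there is a bijection $f\colon S\to S'$ such that $\varphi$ takes the pencils at $p$ exactly to the pencils at $f(p)$. Then $p\in a$ if and only if $f(p)\in\varphi(a)$. In other words, $\varphi(a)=f(a)$ for all $a\in C$.

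It remains to see that $f$ is continuous. Let $p_n\to p$, and choose $u_n\in G$ tending to the identity with $u_n(p)=p_n$. If $a\in C$ passes through $p$, then $f(p_n)\in\varphi(u_na)$ and $\varphi(u_na)\to\varphi(a)$. By \eqref{eq:limit}, every accumulation point of $f(p_n)$ lies on $f(a)$. The intersection of all these curves $f(a)$ is $\{f(p)\}$, so $f(p_n)\to f(p)$. A continuous bijection of closed surfaces is a homeomorphism.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

In an admissible topology on a family, each class is connected. Each class is also open, because curves in a common annulus are isotopic. So the classes are the connected components, and homeomorphisms take classes to classes. Proposition~\ref{reconstruct} will give one homeomorphism of surfaces for each class. The following lemma compares them.

\begin{lemma}\label{glue}
Let $\varphi\colon X\to X'$ be a bijection of families that carries an invariant relation $E$ to an invariant relation $E'$. Suppose that $\varphi$ is induced by homeomorphisms $f_1,f_2\colon S\to S'$ on classes $C_1,C_2\subset X$, respectively. If $E$ is nonconstant on $C_1\times C_2$, then $f_1=f_2$.
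\end{lemma}

\begin{proof}
Let $a\in C_1$. Since $G$ is transitive on $C_1$, the function $b\mapsto E(a,b)$ is nonconstant on $C_2$. It is invariant under the stabilizer of $a$ in $G$. It equals $b\mapsto E'(f_1a,f_2b)$, so it is also invariant under the stabilizer of $f_2^{-1}f_1a$. It is not $G$-invariant, so $f_2^{-1}f_1a=a$ by Lemma~\ref{generate}. This holds for every $a\in C_1$, so $f_1=f_2$ by the same lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{metrictheorem}]
Let $\varphi\colon X\to X'$ be a bijective isometry. The coarse topologies depend only on the metrics, so $\varphi$ is a homeomorphism for them. They are admissible by Propositions~\ref{topology} and~\ref{upper}. Hence $\varphi$ takes each class $C$ to a class $C'$.

For every $r$, the map $\varphi$ carries $E_r$ to the corresponding relation $E_r'$ on $X'$. For large $r$, these relations are sharp on $C$ and $C'$ by Lemma~\ref{wall}. By Proposition~\ref{reconstruct}, $\varphi|_C$ is induced by a homeomorphism $f_C\colon S\to S'$. Given two classes $C_1$ and $C_2$, the relation $E_r$ is nonconstant on $C_1\times C_2$ for large $r$, because classes are unbounded. By Lemma~\ref{glue}, $f_C$ does not depend on $C$. Uniqueness follows from Lemma~\ref{generate}.
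\end{proof}

\begin{proof}[Proof of Corollary~\ref{uniform}]
The formula $\rho(x,y)=\sup_{h\in H}d(hx,hy)$ defines an $H$-invariant fine metric on $X$. Apply Theorem~\ref{metrictheorem}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maintheorem}]
Let $X$ be the vertex set of $\Gamma$. The natural map is injective by Lemma~\ref{generate}. We consider two cases.

\pit{Case 1: $\Gamma$ is connected} Let $\rho$ be the path metric of $\Gamma$. Boundedness gives $d\leq L\rho$ for some $L$. The group $\Homeo(S)$ has finitely many orbits of edges in $\fine(S)$. So there is $N$ such that $\rho(a,b)\leq N$ whenever $a,b\in X$ are adjacent in $\fine(S)$.

Let $v_0,\dots,v_n$ be a geodesic of $\fine(S)$ with endpoints in $X$. If an interior vertex $v_i$ is separating, then $S$ is not the torus, and the intersecting curves $v_{i-1}$ and $v_{i+1}$ lie on the same side of $v_i$. We may replace $v_i$ by a nonseparating curve on the other side. Doing this one vertex at a time gives a geodesic contained in $X$. Hence $\rho\leq Nd$. So $\rho$ is a fine metric, and Theorem~\ref{metrictheorem} shows that every automorphism of $\Gamma$ is induced by a homeomorphism.

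\pit{Case 2: $\Gamma$ is disconnected} If $\Gamma$ has no edges, then a transposition of two vertices is an automorphism. Otherwise, let $\Gamma_0$ be a component that contains an edge $\{a,b\}$. It is preserved by the stabilizers of $a$ and $b$, so it is a union of classes by Lemma~\ref{generate}. (This also proves the connectivity criterion stated in the introduction.) We obtain an automorphism by applying a nontrivial element of $G$ on $\Gamma_0$ and the identity elsewhere.

In either situation we have a nontrivial automorphism that fixes every curve in some class. By Lemma~\ref{generate}, it is not induced by a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{subgraphs}]
Give $X$ the topology with basis the sets $X(W)$, for $W\subset S$ open. It is admissible. We claim that it is generated by the links $X(S\setminus b)$ of the vertices $b\in X$.

Let $a\in X(W)$. Choose a closed annular neighborhood $A\subset W$ of $a$, and triangulate $S\setminus\operatorname{int}A$. Each edge of the triangulation lies on a curve $b_i$ that is isotopic to $a$ and disjoint from $a$. To find one, take a parallel copy of $a$ in the appropriate component of $S\setminus a$ and isotope a subarc onto the edge. A curve that misses every $b_i$ cannot lie in a triangle, since it is essential, so it lies in $A$. Thus $a\in\bigcap_iX(S\setminus b_i)\subset X(W)$, which proves the claim.

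It follows that every automorphism $\varphi$ of the subgraph is a homeomorphism of $X$, and so permutes the classes. Disjointness is sharp on each class, by Lemma~\ref{crit}(2) applied to two isotopic curves that touch at a single point. By Proposition~\ref{reconstruct}, $\varphi$ is induced by a homeomorphism on each class. By Lemma~\ref{glue}, two classes that contain adjacent vertices give the same homeomorphism. The subgraph is connected, so one homeomorphism induces $\varphi$. It is unique by Lemma~\ref{generate}.
\end{proof}

\end{document}
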